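\documentclass[twoside,11pt,reqno]{amsart}
\usepackage{amsmath,amssymb}

\numberwithin{equation}{section}
\makeatletter
\def\thesubsection{\S\thesection-\alph{subsection}}
\def\Point#1{\refstepcounter{subsection}\vspace{2mm}
\noindent\thesubsection. {\bf #1.}}
\makeatother

\newtheorem{Lemma}[equation]{Lemma}
\newtheorem{Theorem}[equation]{Theorem}
\newtheorem{Corollary}[equation]{Corollary}
\newtheorem{Remark}[equation]{Remark}
\newtheorem{Example}[equation]{Example}

\def\C{{\mathbb C}}
\def\Z{{\mathbb Z}}
\def\D{{\mathcal D}}
\def\u{{\mathfrak u}}
\def\la{{\lambda}}
\def\eps{{\varepsilon}}
\def\ev{{\operatorname{ev}}}
\def\ind{{\operatorname{ind}}}
\def\wt{{\operatorname{wt}}}
\def\sgn{{\operatorname{sgn}}}
\def\Ext{{\operatorname{Ext}}}

\begin{document}
\title[A Borel-Weil-Bott theorem for $Q(n)$]{\boldmath
A Borel-Weil-Bott theorem for all weights of the supergroup $Q(n)$}
\author{Claude}
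\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

Let $G$ be the complex supergroup $Q(n)$ and $B$ its Borel subgroup of lower
triangular matrices. Each $\mu\in\Z^n$ determines an irreducible
$B$-supermodule $\u(\mu)$, hence a homogeneous sheaf on $G/B$. The
Borel-Weil-Bott problem asks for the cohomology of this sheaf. Penkov solved it
for typical weights \cite{P1,P2} and treated generic weights in \cite{P3}.
Penkov and Serganova \cite{PS1,PS2} studied dominant sheaves on the quotient of
$G$ by the maximal parabolic subgroup of type $(1,n-1)$, and deduced an algorithm
for the irreducible characters. Brundan \cite{B1} then found a closed formula for
the multiplicities of the irreducibles in the {\em Euler characteristic}
attached to a {\em dominant} weight. The inverse of his matrix was described by
Su and Zhang \cite{SZ}, with a recent correction by Sergeev \cite{S}. The
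individual cohomology groups have been computed for $\mu=0$ in \cite{GGNW}, where
the general problem is recorded as open, and for large weights in \cite{GN}.

In this article we find the composition factors of every cohomology group for
every weight $\mu\in\Z^n$. Brundan's formula is the specialization to dominant
$\mu$ and $t=-1$ of the formula below.

The proof removes the arcs of a cap diagram one at a time by means of
translation functors. This way of attacking cohomology comes from
\cite{PS1}, see also \cite{GS}, and we rely on the description of the
translates of irreducibles in \cite{B1}. The diagrams are a variant of
those in \cite{BS,SZ}. What has to be added is control over the
connecting homomorphisms, which Euler characteristics do not see. We obtain it by
writing certain induced complexes as tensor products with Koszul objects for the
ring $\Ext^\bullet_G(\C,\C)$. These are analogues of Carlson's modules \cite{Ca},
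and the ring is known from \cite{BKN}.

Some combinatorics is needed to state the result. For $\mu\in\Z^n$, let $z(\mu)$
be the number of zero entries, let $h(\mu)=n-z(\mu)$, and put
$$
s(\mu)=\sum_{r<r'}\sgn(\mu_{r'}-\mu_r).
$$
For $a\geq0$, let $W_a=W_a(\mu)$ be the word formed by the entries of $\mu$ equal
to $\pm a$, in their given order. Call $\mu$ {\em alternating} if no $W_a$ with
$a>0$ has two equal neighbouring entries. In that case a positive integer $a$ is
called {\em empty}, a {\em core}, or {\em full} for $\mu$, according as the
length of $W_a$ is zero, odd, or even and positive. The {\em sign} of a core is
the sign of the first entry of $W_a$. Let $m_a=m_a(\mu)$ be the integer part of
half the length of $W_a$, the number of {\em pairs} at $a$. Let $\sigma_a$ be the
sign of the first entry of $W_a$ if $a$ is full, and let $\sigma_a=0$ for all
other $a\geq0$.

The irreducible $G$-supermodules $L(\la)$ are indexed by the set $\Z^n_+$ of
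{\em dominant} weights: the weakly decreasing $\la\in\Z^n$ with no repeated
non-zero entry. These are alternating. Read the full integers of $\la$ as opening
brackets and its empty integers as closing brackets, from left to right. A
matched pair $(a,b)$ is a {\em cap} of $\la$. If $f_1<f_2<\cdots$ are the
unmatched empty integers, then $(0,f_j)$ for $j=1,\dots,z(\la)$ are the
{\em rays} of $\la$. Caps and rays together are the {\em arcs}.

Let $\mu$ be alternating and have the same signed cores as $\la$. The
{\em excess} of an arc $C=(a,b)$ of $\la$ is
$$
e_C=m_b(\mu)+2\sum_{a<c<b}\bigl(m_c(\mu)-m_c(\la)\bigr)+
\begin{cases}
m_a(\mu)&\text{if $C$ is a cap,}\\
z(\mu)-j+1&\text{if $C=(0,f_j)$.}
\end{cases}
$$
Let $t=v^2$ be indeterminates. Set $\Phi_C=0$ if $e_C\leq0$, and otherwise
$$
\Phi_C=\sum_{\eta=\pm1,\ \ \sigma_a\neq\eta,\ \ \sigma_b\neq-\eta}v^{\eta(e_C-1)},
$$
where $\sigma_a,\sigma_b$ refer to $\mu$. Finally let
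$[m]^!=\prod_{j=1}^m(1+t+\dots+t^{j-1})$.

\vspace{1mm}
\noindent{\bf Main Theorem.}
{\em Let $\mu\in\Z^n$ and $z=z(\mu)$. Let $P\supseteq B$ be a parabolic subgroup
with diagonal blocks of sizes $n_1,\dots,n_l$, such that $\mu$ vanishes on each
block of size greater than one; for instance $P=B$. Put
$H^i(G/P,\mu)=R^i\ind_P^G\u(\mu)$.
\begin{itemize}
\item[(1)] All $H^i(G/P,\mu)$ vanish if and only if $\mu$ is not alternating.
\item[(2)] If $\mu$ is alternating, then $L(\la)$ can occur only if $\la$ has
the same signed cores as $\mu$. For such $\la\in\Z^n_+$,
$$
\sum_{i\geq0}[H^i(G/P,\mu):L(\la)]\,t^i=
\frac{[z]^!}{[n_1]^!\cdots[n_l]^!}\cdot
\frac{v^{\binom n2+s(\mu)}}{\prod_{j=0}^{z-1}(1+t^j)}\cdot\prod_C\Phi_C,
$$
where $C$ runs over the arcs of $\la$.
\end{itemize}}
\vspace{1mm}

For dominant $\mu$ and the largest possible $P$, the right hand side is zero or a
product of binomials $1+t^\ell$ (Corollary~\ref{dom}). This also gives the exact
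range of Kempf vanishing (Corollary~\ref{kempf}): the higher cohomology is zero if
and only if, whenever $b>0$ and $-b$ are both entries of $\mu$, fewer than $b$
entries of $\mu$ have absolute value less than $b$.

In \S\ref{ind} we set up parabolic induction and the Koszul objects. In
\S\ref{moves} we follow both sides of the formula through some local changes to
$\mu$ and $\la$. One configuration is harder than the others and is treated
in \S\ref{long}. The theorem and its corollaries are proved in \S\ref{cf}.

\vspace{1mm}
\noindent{\em Notation.}
Weights are regarded as words, and $(\mu,\nu)$ inside $D(\cdot)$ or $s(\cdot)$
denotes concatenation. The $r$th unit vector is $\delta_r$. Inequalities between
polynomials are coefficientwise, and $\doteq$ means equality up to a power of $t$.

\section{Parabolic induction}\label{ind}

\Point{Supermodules}
We use the setup of \cite[\S4-a]{B1}. Thus $H$ is the Cartan subgroup of $G$,
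$T=H_\ev$ is the maximal torus, $V$ is the natural supermodule, and $\u(\mu)$ has
dimension $2^{\lceil h(\mu)/2\rceil}$. For dominant $\la$, the supermodule
$L(\la)$ has highest weight space $\u(\la)$. It is the socle of $H^0(G/B,\la)$ and
occurs there once. Its weight spaces with first coordinate $\la_1$ span the
irreducible $Q(1)\times Q(n-1)$-supermodule of highest weight $\la$, which we call
its {\em top layer}. The trivial $Q(n)$-supermodule is denoted $\C_n$.

Let $\D_n$ be the bounded derived category of finite dimensional
$Q(n)$-supermodules with even morphisms. Parity will play no role. We count $L$
and $\Pi L$ as the same composition factor and sum $\Ext$ groups over both
parities. We write $Z\approx Z'$ if $Z$ and $Z'$ become isomorphic once $\Pi$ is
applied to some direct summands. The composition factors of $Z\in\D_n$ are those
of its cohomology, and we set
$$
[Z:\la]=\sum_i[H^i(Z):L(\la)]\,t^i.
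$$
Say that $Z$ is {\em filtered by} $Z_1,\dots,Z_k$ if there is a chain of $k$
morphisms from $0$ to $Z$ whose successive cones are $\approx Z_1,\dots,Z_k$. Then
$[Z:\la]\leq\sum_j[Z_j:\la]$, and the two sides agree at $t=-1$. If $Z=0$ and only
$Z_j$ and $Z_{j'}$ can be non-zero, with $j<j'$, then $Z_{j'}\approx Z_j[1]$.

Put $\wt(\mu)=\sum_r\eps_{\mu_r}$, where $\eps_1,\eps_2,\dots$ are independent,
$\eps_0=0$ and $\eps_{-a}=-\eps_a$. Two highest weights give the same central
character if and only if they have the same value of $\wt$ \cite[\S4-d]{B1}. So
$\D_n$ is a direct sum of {\em blocks} indexed by these values. For an alternating
weight, $\wt$ records precisely the signed cores.

\Point{The induction product}
For $Z\in\D_m$ and $Z'\in\D_n$, define
$$
Z\circ Z'=R\,\ind_P^{Q(m+n)}(Z\boxtimes Z')\in\D_{m+n},
$$
where $P\supseteq B$ has Levi subgroup $Q(m)\times Q(n)$. We use freely the
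transitivity of induction, which makes $\circ$ associative, as well as the tensor
identity and Frobenius reciprocity; see \cite[I.4]{J} and \cite{B2}. Two further
standard facts are needed, see \cite{P2,B2}.
\begin{itemize}
\item[(I1)] If $Z$ and $Z'$ lie in blocks $\gamma$ and $\gamma'$, then $Z\circ Z'$
lies in the block $\gamma+\gamma'$. Indeed, the center of the enveloping algebra
acts on the sheaf induced from an irreducible $P$-supermodule by the central
character of its highest weight.
\item[(I2)] The sheaf on $G/P$ induced from $M$ has a $G_\ev$-equivariant
filtration with sections $\Omega^p\otimes\mathcal L_\ev(M)$, $p\geq0$. Here
$\mathcal L_\ev(M)$ is the vector bundle on $G_\ev/P_\ev$ induced from $M$, and
$\Omega^p$ is the bundle of $p$-forms.
\end{itemize}

It is convenient to work first with the injective $H$-supermodule
$X_\mu=\ind_T^H\C_\mu$ in place of $\u(\mu)$. For $n=1$ we have
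$X_a\approx\u(a)$ if $a\neq0$, while $X_0$ is a non-split extension of two trivial
supermodules. Let
$$
D(\mu)=R\,\ind_B^GX_\mu\approx X_{\mu_1}\circ\cdots\circ X_{\mu_n}.
$$
Comparing dimensions,
\begin{equation}\label{copies}
\u(\mu_1)\boxtimes\cdots\boxtimes\u(\mu_n)\approx
\u(\mu)^{\oplus2^{\lfloor h(\mu)/2\rfloor}}.
\end{equation}
By the tensor identity for $T\subset H$ and for $B\subset G$, the tensor product
of $D(\mu)$ with a $G$-supermodule $M$ is filtered by the objects
$D(\mu+\nu)^{\oplus\dim M_\nu}$, the lower weights $\nu$ coming first.

\Point{Translation functors}
For $i\geq0$, let $F_i$ be the exact functor which tensors an object of the block
$\gamma$ with $V$ and projects onto the block $\gamma+\eps_{i+1}-\eps_i$. It is
denoted $\operatorname{Tr}^i$ in \cite{B1}. The tensor identity and (I1) give:
\begin{itemize}
\item[(F1)] $F_i(Z\circ Z')$ is filtered by $Z\circ F_iZ'$ and $F_iZ\circ Z'$;
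\item[(F2)] $F_iD(\mu)$ is filtered by the $D(\mu+\delta_r)^{\oplus2}$ with
$\mu_r\in\{i,-i-1\}$, in order of decreasing $r$.
\end{itemize}
The next theorem is proved in \cite[\S4-f]{B1}; we have made it explicit using the
list of $i$-strings in \cite[\S3-d]{B1}.

\begin{Theorem}[Brundan]\label{tr}
Let $\la\in\Z^n_+$. Put $\kappa=1$ if $i=0$ and $h(\la)$ is even, and $\kappa=2$
otherwise.
\begin{itemize}
\item[(i)] Suppose $i\geq1$ is a positive core and $i+1$ is not a core. Then
$F_iL(\la)\approx L(\la')^{\oplus\kappa}$, where $\la'$ is obtained by
interchanging the absolute values $i$ and $i+1$.
\item[(ii)] Suppose $i\geq1$ and neither $i$ nor $i+1$ is a core. Then
$F_iL(\la)=0$ unless $(i,i+1)$ is a cap. In that case
$F_iL(\la)\approx L(\la')^{\oplus\kappa}$, where $\la'$ is obtained by replacing
the entry $i$ by $i+1$.
\item[(iii)] Suppose $i=0$ and $1$ is not a core. Then $F_0L(\la)=0$ unless
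$(0,1)$ is a ray. In that case $F_0L(\la)\approx L(\la')^{\oplus\kappa}$, where
$\la'$ is obtained by replacing the first zero by $1$.
\end{itemize}
\end{Theorem}

The hypotheses on cores depend only on the block, and $\la\mapsto\la'$ is
injective on each block. So whenever $\la'$ is defined and $Z$ lies in the block
of $\la$,
\begin{equation}\label{trm}
[F_iZ:\la']=\kappa\,[Z:\la].
\end{equation}

\begin{Lemma}\label{iso}
{\rm(i)} If $Z$ lies in the block $0$ and $F_iZ=0$ for all $i\geq1$, then all
composition factors of $Z$ are trivial.

{\rm(ii)} Let $0\leq k\leq a\leq b$. Suppose that $Z\in\D_{b-a+2k}$ lies in a block
whose cores are $a+1,\dots,b$, and that $F_iZ=0$ for $i<a$ and for $i>b$. Then the
only possible composition factor of $Z$ is $L(\nu)$, where $z(\nu)=0$ and the full
integers of $\nu$ are $a-k+1,\dots,a$.
\end{Lemma}

\begin{proof}
Let $L(\nu)$ be a composition factor. It is killed by each $F_i$ that kills $Z$.
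In (i), Theorem~\ref{tr}(ii) shows that $\nu$ has no caps, so $\nu=0$. In (ii), it
shows that no full integer exceeds $b$, and that a full $i<a$ is followed by a
full $i+1$. So the full integers are $a-k'+1,\dots,a$ for some $k'\leq k$. If
$k'<k$, then $z(\nu)>0$ and $1$ is empty. Hence $F_0L(\nu)\neq0$ although $0<a$, a
contradiction.
\end{proof}

\Point{Koszul objects}
Write $\mathsf H(Z)=\Ext^\bullet_{Q(n)}(\C_n,Z)$ for $Z\in\D_n$. By
\cite[Theorems 2.5.1, 2.5.2]{BKN}, the ring $A_n=\mathsf H(\C_n)$ is the ring of
$GL(n)$-invariant polynomials on the odd part of $\mathfrak q(n)$, which is the
space of $n\times n$ matrices. So $A_n=\C[\zeta_1,\dots,\zeta_n]$, where $\zeta_j$
is the trace of the $j$th exterior power and has degree $j$. We put $\zeta_0=1$
and $\zeta_j=0$ for $j>n$. Restriction to a Levi subgroup with two factors sends
$\zeta_j$ to $\sum_i\zeta_i\otimes\zeta_{j-i}$.

Let $P$ be a parabolic subgroup with Levi subgroup $L$, and let $M$ be an
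$L$-supermodule on which the center of $L_\ev$ acts trivially. This center has no
invariants in the higher cohomology of the unipotent radical of $P$. Hence
inflation $\Ext^\bullet_L(\C,M)\to\Ext^\bullet_P(\C,M)$ is an isomorphism. By
Frobenius reciprocity and the K\"unneth formula it follows that
\begin{equation}\label{kun}
\mathsf H(Z\circ Z')\cong\mathsf H(Z)\otimes\mathsf H(Z')
\end{equation}
for $Z\in\D_m$ and $Z'\in\D_n$ in the block $0$, with $A_{m+n}$ acting by
restriction.

Tensoring with $\zeta_j$ gives a morphism $\Pi^jZ[-j]\to Z$, natural in $Z$. We
call it the action of $\zeta_j$ on $Z$. Let $K_j$ be its cone for $Z=\C_n$, so that
its cone in general is $Z\otimes K_j$. The object $K_j$ has two composition
factors, both trivial, in degrees $0$ and $j-1$. For $n=1$ we have
$K_1\approx X_0$.

\begin{Lemma}\label{kos}
Let $Z\in\D_n$ and $j\geq1$.
\begin{itemize}
\item[(i)] $[Z\otimes K_j:\la]=(1+t^{j-1})[Z:\la]$ and
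$F_i(Z\otimes K_j)\approx F_iZ\otimes K_j$.
\item[(ii)] Let $Y\in\D_m$ be induced from an injective supermodule $X$ for the
Cartan subgroup of $Q(m)$, for instance $Y=D(\mu)$. Then the action of $\zeta_j$
on $Y\circ Z$ is induced by its action on $Z$, and
$(Y\circ Z)\otimes K_j\approx Y\circ(Z\otimes K_j)$. The same holds for
$Z\circ Y$.
\end{itemize}
\end{Lemma}

\begin{proof}
Part (i) holds because the cohomology of a tensor product is the tensor product of
the cohomologies. For (ii), write $Y\circ Z=R\,\ind_P^G(X\boxtimes Z)$, where $P$
has Levi subgroup $L=Q(1)^m\times Q(n)$. By the tensor identity, the action of
$\zeta_j$ is induced by the action on $X\boxtimes Z$ of its restriction to $P$. As
explained above, this restriction is inflated from $L$. It equals
$1\otimes\zeta_j$ plus terms of positive degree in the factor $Q(1)^m$. Those terms
act as zero because $X$ is injective. Now take cones.
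\end{proof}

\begin{Lemma}\label{zero}
The following hold in $\D_z$ for $z\geq1$.
\begin{itemize}
\item[(i)] $\C_1\circ\cdots\circ\C_1$ is a direct sum of shifts of trivial
supermodules, with graded dimension $[z]^!$.
\item[(ii)] $D(0^z)\approx K_1\otimes\cdots\otimes K_z$.
\item[(iii)] $X_1\circ\C_{z-1}\approx V\approx F_0\C_z$.
\end{itemize}
\end{Lemma}

\begin{proof}
By (F1) and Lemma~\ref{iso}(i), the objects $\C_1\circ\cdots\circ\C_1$ and
$X_0\circ\C_{z-1}$ have only trivial composition factors. A non-zero object $Z$
with this property has $\mathsf H(Z)\neq0$, as one sees from its lowest
cohomology. So a morphism between such objects is an isomorphism as soon as it
induces an isomorphism on $\mathsf H$.

(i) By (\ref{kun}), $\mathsf H(\C_1\circ\cdots\circ\C_1)$ is a polynomial ring in
$z$ variables of degree one, with $A_z$ acting as the symmetric polynomials. It is
free over $A_z$ of graded rank $[z]^!$. A homogeneous basis defines the required
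isomorphism.

(ii) By (\ref{kun}), $\mathsf H(X_0\circ\C_{z-1})\cong A_z/(\zeta_z)$. The
generator is a morphism $\C_z\to X_0\circ\C_{z-1}$ killed by $\zeta_z$. It
therefore extends to $K_z$, and the extension induces an isomorphism on
$\mathsf H$. So $X_0\circ\C_{z-1}\approx K_z$. Now use Lemma~\ref{kos}(ii) and
induction on $z$.

(iii) The sections in (I2) are the bundles $\Omega^p(1)^{\oplus2}$ on
$\mathbb P^{z-1}$, which are acyclic for $p>0$. So $X_1\circ\C_{z-1}$ is a
supermodule with the character of $V$. The second isomorphism is clear.
\end{proof}

\section{Local moves}\label{moves}

\Point{Rank two}
We begin with a calculation on the projective line.

\begin{Lemma}\label{two}
{\rm(i)} $D(a,a)=0$ for $a\neq0$.

{\rm(ii)} If $x>y$, then $R\,\ind_B^{Q(2)}\u(x,y)$ is concentrated in degree $0$.
If also $x+y\neq0$, then $\u(x)\circ\u(y)\approx(\u(y)\circ\u(x))[1]$ and
$D(x,y)\approx D(y,x)[1]$.
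\end{Lemma}

\begin{proof}
(i) No dominant weight has $\wt$ equal to $2\eps_a$.

(ii) Let $d=x-y$. The sections in (I2) are sums of line bundles of degrees $d$ and
$d-2$ for $\u(x,y)$, and of degrees $-d$ and $-d-2$ for $\u(y,x)$. So the first
sheaf has only $H^0$, the second has only $H^1$, and these have the same
character. If $x+y\neq0$, then $(x,y)$ is the only dominant weight in its block.
Looking at the highest weight space, both supermodules are $\approx L(x,y)$. This
gives the claims by (\ref{copies}), except for the last one when $x$ or $y$ is
zero. In that case tensor with $K_1$ and use Lemma~\ref{kos}(ii).
\end{proof}

Thus neighbouring entries of different absolute values may be interchanged in
$D(\mu)$ at the cost of a shift. In particular, $D(\mu)=0$ unless $\mu$ is
alternating. Define
$$
p(\mu,\la)=2^{-\lfloor h(\mu)/2\rfloor}\,v^{-\binom n2-s(\mu)}\,[D(\mu):\la].
$$
The interchange of $(x,y)$ with $x>y$ multiplies $[D(\mu):\la]$ by $t$ and adds
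$2$ to $s(\mu)$. So {\em $p(\mu,\la)$ depends on $\mu$ only through the words
$W_a(\mu)$}, and we may interleave these words in any way we like.

A {\em couple} $(\mu,\la)$ will mean an alternating $\mu$ and a dominant $\la$ of
the same length with the same signed cores. Its {\em atypicality} is
$$
z(\mu)+2\sum_{a\geq1}m_a(\mu)=z(\la)+2\sum_{a\geq1}m_a(\la).
$$
Put $\Phi(\mu,\la)=\prod_C\Phi_C$, and call the couple {\em good} if
$p(\mu,\la)=\Phi(\mu,\la)$. Our aim is to show that every couple is good. From now
on, $W_a$, $m_a$, $\sigma_a$ and the words ``full'' and ``empty'' refer to $\mu$
unless we say otherwise.

\Point{Moving pairs}
Call an arc {\em free} if neither of its ends is full.

\begin{Lemma}\label{pos}
Suppose that $e_C>0$ for all free arcs $C$. Then $e_C>0$ for all arcs, and every
full integer is an end of an arc.
\end{Lemma}

\begin{proof}
Put $\bar e_C=e_C+m_a+m_b-2$ for a cap $C=(a,b)$, and $\bar e_C=e_C+m_b-1$ for a
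ray $C=(0,b)$. The arcs are nested, each ray lying under the next. By definition,
$e_C$ is the sum of the following terms: $m_c$ for each non-zero end $c$ of $C$;
$\bar e_{C'}$ for each maximal arc $C'$ under $C$; $2m_c$ for each core $c$ under
$C$ but under no such $C'$; and $z(\mu)$ if $C$ is the first ray. The excess of a
free cap is even. Induction on the nesting now shows that $e_C>0$ and
$\bar e_C\geq0$ for all $C$.

In the same way, the difference of the two expressions for the atypicality is the
sum of $\bar e_C$ over the maximal arcs, of $2m_c$ over the $c\geq1$ not on or
under any arc, and of $z(\mu)$ if there are no rays. This difference is zero, so
all these $m_c$ vanish. Finally, an integer under an arc is either a core or an
end of an arc.
\end{proof}

\begin{Lemma}\label{hop}
Let $a\geq0$ and $b=a+1$. Let $\mu$ be alternating with $W_b$ non-empty, and with
$W_a$ non-empty if $a>0$. Let $\mu^a$ and $\mu^b$ be alternating weights obtained
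by lengthening $W_a$, respectively $W_b$, by two entries, keeping the first entry
unchanged. Then for every couple $(\mu^a,\la)$,
$$
p(\mu^b,\la)=v^{-\sigma_a-\sigma_b}p(\mu^a,\la),\qquad
\Phi(\mu^b,\la)=v^{-\sigma_a-\sigma_b}\Phi(\mu^a,\la).
$$
\end{Lemma}

\begin{proof}
We first claim that the zero object of $\D_2$ is filtered by
\begin{equation}\label{four}
D(-b,b)^{\oplus2},\quad D(-a,a)^{\oplus2},\quad D(a,-a)^{\oplus2},\quad
D(b,-b)^{\oplus2}.
\end{equation}
For $a\geq1$, Lemma~\ref{two}(ii) says that zero is filtered by $D(-b,a)$ and
$D(a,-b)$; now apply $F_a$. For $a=0$, tensor $D(1,1)=0$ with $S^2V^*$, whose
weights $(-2,0)$, $(-1,-1)$, $(0,-2)$ have multiplicities $2,4,2$.

Let $x$ be the last entry of $W_a$ (or $x=0$ if $a=0$), let $y$ be the first entry
of $W_b$, and let $R$ consist of the entries of $\mu$ outside $W_a$ and $W_b$.
Multiply (\ref{four}) by $D(W_a)$ on the left and by $D(W_b,R)$ on the right. The
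only alternating words that arise are
$$
\mu^a=(W_a,-x,x,W_b,R),\qquad\mu^b=(W_a,y,-y,W_b,R).
$$
The term $\mu^b$ is the later one if and only if $y>0$. With $\xi=\sgn\,x$ and
$\eta=\sgn\,y$, we get $[D(\mu^b):\la]=t^{-\eta}[D(\mu^a):\la]$, except that for
$a=0$ there is an extra factor $2$ on the right. That factor is absorbed by the
normalization of $p$, since then $h(\mu^b)=h(\mu^a)+2$.

Next we compute $s(\mu^b)-s(\mu^a)$. The inserted pair itself contributes
$-\eta-\xi$. The word $W_a$ contributes the sum of the signs of its entries, which
is $\xi+\sigma_a$. The word $W_b$ contributes minus the sum of the signs of its
entries, which is $\sigma_b-\eta$. The word $R$ contributes nothing. The total is
$\sigma_a+\sigma_b-2\eta$, and the formula for $p$ follows.

Now consider $\Phi$. Passing from $\mu^a$ to $\mu^b$ changes $e_C$ only for arcs
$C$ having $a$ or $b$ as a full end. So by Lemma~\ref{pos}, either both sides
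vanish, or all excesses are positive on both sides and each full integer is an end
of an arc. Assume the latter. If $(a,b)$ is a cap, its excess does not change, and
its factor is zero unless $\sigma_a+\sigma_b=0$. Otherwise let $c\in\{a,b\}$ be
full. If $c$ is the left end of $C$, then $e_C$ goes up by one and only the power
$v^{-\sigma_c(e_C-1)}$ can occur in $\Phi_C$. If $c$ is the right end, then $e_C$
goes down by one and only $v^{\sigma_c(e_C-1)}$ can occur. In both cases $\Phi_C$
is multiplied by $v^{-\sigma_c}$.
\end{proof}

We describe the passage between $\mu^a$ and $\mu^b$ as {\em moving a pair}.

\begin{Corollary}\label{nonzero}
If $\mu$ is alternating, then $D(\mu)\neq0$.
\end{Corollary}

\begin{proof}
Choose $M\geq\max_r|\mu_r|$. Append a word $R$ so that $(\mu,R)$ is alternating,
with cores $1,\dots,M$ and no entry of larger absolute value. Moving all pairs to
$0$ and reordering gives a dominant weight $\la$, and $p(\la,\la)\neq0$. Hence
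$D(\mu)\circ D(R)\neq0$.
\end{proof}

\Point{Raising an entry}
Observe that $s(\mu+\delta_r)-s(\mu)$ is the number of entries equal to $\mu_r$ or
$\mu_r+1$ to the left of position $r$, minus the number of such entries to the
right. Suppose that $\la'$ is defined in Theorem~\ref{tr}, and that the only
alternating term of $F_iD(\mu)$ in (F2) is $\mu'=\mu+\delta_r$, with
$\mu_r\neq0$. Then (\ref{trm}) gives
\begin{equation}\label{one}
p(\mu,\la)=v^{s(\mu')-s(\mu)}p(\mu',\la').
\end{equation}
For $i=0$ we have used here that $h(\mu')=h(\mu)-1$ and $h(\mu)\equiv h(\la)$
modulo $2$, so that
$2/\kappa=2^{\lfloor h(\mu)/2\rfloor-\lfloor h(\mu')/2\rfloor}$.

\begin{Lemma}\label{raise}
Let $(\mu,\la)$ be a couple such that $b=a+1$ is full, and such that $\la'$ is
defined in Theorem~\ref{tr} for $i=a$. Define $\mu'$ by deleting the entry $-b$
from one end of $W_b$ and adding an entry $-a$ at the same end of $W_a$. Let $N$
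be the number of entries of $\mu$ equal to $-a$. Then
$$
p(\mu,\la)=v^{\sigma_b(m_b-1+N)}p(\mu',\la').
$$
\end{Lemma}

\begin{proof}
Arrange $\mu$ as $(W_a,W_b,R)$ if $\sigma_b=1$, and as $(W_b,W_a,R)$ if
$\sigma_b=-1$. Raising an entry $a$ of $W_a$, or an interior entry $-b$ of $W_b$,
produces two neighbouring entries $b$ in the new word $W_b$. So only the term
$\mu'$ can survive in (F2). If $\mu'$ is alternating, apply (\ref{one}). If not,
both sides are zero.
\end{proof}

\Point{Moving cores}
Call a core $a$ {\em simple} if $m_a=0$.

\begin{Lemma}\label{core}
The following operations on a couple $(\mu,\la)$ change neither $p$ nor $\Phi$.
\begin{itemize}
\item[(i)] Reversing and negating both $\mu$ and $\la$. This changes the signs of
all cores.
\item[(ii)] Interchanging the absolute values $a$ and $a+1$ in both $\mu$ and
$\la$, where $a\geq1$, one of the two is a simple core, and the other is not a
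core.
\item[(iii)] Adding a sufficiently large entry $M$ at the start of both $\mu$ and
$\la$.
\end{itemize}
\end{Lemma}

\begin{proof}
The statements about $\Phi$ are clear.

(i) Consider the automorphism of $G$ which acts on the even and odd parts of
$\mathfrak q(n)$ by $-1$ and $\sqrt{-1}$ times transposition in the antidiagonal.
It preserves $B$ and $H$, and it reverses and negates weights. This operation on
weights preserves $s$.

(ii) By (i) we may assume that the core is positive. The operation is an
involution, so we may also assume that the core is $a$. Put $b=a+1$ and use
Theorem~\ref{tr}(i). If $b$ is empty, the claim is (\ref{one}). If $b$ is full,
Lemma~\ref{raise} gives $p(\mu,\la)=v^{\sigma_b(m_b-1)}p(\mu',\la')$. In $\mu'$
the integer $a$ is full with one pair and sign $\sigma_b$, while $b$ is a positive
core with $m_b-1$ pairs. Move these pairs to $a$. By Lemma~\ref{hop}, the
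resulting power of $v$ cancels the previous one.

(iii) Fix $\nu\in\Z^n_+$ and apply (I2) to $X_M\circ L(\nu)$. The section
$\Omega^p\otimes\mathcal L_\ev$ is built from irreducible homogeneous bundles with
highest weights $(M-p,\beta)$, where $\beta$ ranges over a finite set independent
of $M$. For large $M$ these weights are all dominant for $GL(n+1)$. So
$X_M\circ L(\nu)$ is concentrated in degree $0$, its weights have first coordinate
at most $M$, and those with first coordinate $M$ give the character of
$X_M\boxtimes L(\nu)$. By (I1), $M$ is a positive core of every composition
factor, so each factor has the form $L(M,\nu')$. Comparing top layers, the only
factor is $L(M,\nu)$. It occurs once if $h(\nu)$ is even and twice if $h(\nu)$ is
odd.

Apply this to the finitely many composition factors of $D(\mu)$. It follows that
$$
[D(M,\mu):(M,\la)]
=2^{\lfloor(h(\mu)+1)/2\rfloor-\lfloor h(\mu)/2\rfloor}[D(\mu):\la].
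$$
Since $s(M,\mu)=s(\mu)-n$, the claim follows.
\end{proof}

\Point{Short arcs}
We can now remove any arc whose ends are adjacent.

\begin{Lemma}\label{short}
Let $(\mu,\la)$ be a couple such that $\la$ has an arc $C=(a,a+1)$. If all couples
of smaller atypicality are good, then so is $(\mu,\la)$.
\end{Lemma}

\begin{proof}
Put $b=a+1$, and let $\la'$ be as in Theorem~\ref{tr} for $i=a$. The arcs of
$\la'$ are those of $\la$ other than $C$. In each case below we show either that
$p(\mu,\la)=0=\Phi_C$, or that $p(\mu,\la)=\Phi_C\,p(\mu',\la')$ for a couple
$(\mu',\la')$ in which the other arcs keep their factors. This suffices.

{\em Case one: $b$ is full.} Use Lemma~\ref{raise}. We have $N=m_a$ if $a>0$ and
$N=z(\mu)$ if $a=0$, so $m_b+N=e_C$. The word $\mu'$ fails to be alternating
exactly when $\sigma_a=\sigma_b$, and then $\Phi_C=0$. Otherwise
$\Phi_C=v^{\sigma_b(e_C-1)}$, as required. If $C$ is a cap, then $m_a+m_b$ has
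dropped by one for both weights. If $C$ is a ray, then $m_1$ has dropped by one,
$z(\mu)$ has risen by one, and the other rays have been renumbered. Either way the
other excesses are unchanged.

{\em Case two: $b$ is empty and $a>0$.} If $a$ is empty, then $F_aD(\mu)=0$ and
$e_C=0$. If $a$ is full, then the only alternating term $\mu'$ of $F_aD(\mu)$ comes
from raising the entry $a$ at one end of $W_a$. We have
$s(\mu')-s(\mu)=-\sigma_a(m_a-1)$ and $e_C=m_a$. Apply (\ref{one}). The other
excesses are unchanged as in case one.

{\em Case three: $b=1$ is empty.} Here $e_C=z:=z(\mu)$. If $z=0$, then
$F_0D(\mu)=0$. Otherwise write $\mu=(0^z,R)$ and put $\mu'=(1,0^{z-1},R)$. By
Lemmas~\ref{kos} and \ref{zero}(ii),
\begin{align*}
[D(\mu):\la]&=\textstyle\prod_{j=0}^{z-1}(1+t^j)\cdot[\C_z\circ D(R):\la],\\
[D(\mu'):\la']&=\textstyle\prod_{j=0}^{z-2}(1+t^j)\cdot
[X_1\circ\C_{z-1}\circ D(R):\la'].
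\end{align*}
Since $F_0D(R)=0$, Lemma~\ref{zero}(iii) gives
$F_0(\C_z\circ D(R))\approx X_1\circ\C_{z-1}\circ D(R)$. So by (\ref{trm}),
$\kappa[D(\mu):\la]=(1+t^{z-1})[D(\mu'):\la']$. Now
$\kappa=2^{\lfloor h(\mu')/2\rfloor-\lfloor h(\mu)/2\rfloor}$ and
$s(\mu')-s(\mu)=1-z$. Hence $p(\mu,\la)=(v^{z-1}+v^{1-z})p(\mu',\la')$. The drop in
$z(\mu)$ compensates for the renumbering of the other rays.
\end{proof}

\section{A cap around one core}\label{long}

The moves above do not deal with a cap whose ends are both empty and which
encloses some pairs. In this section we treat the case where these pairs all sit
on a single core $c$. Fix $c\geq2$. For $0\leq k<c$, put
\begin{align*}
U_k&=(c,-c,c,\dots,-c,c)\in\Z^{2k+1},\\
\nu_k&=(c,c-1,\dots,c-k,\ k-c,\dots,1-c)\in\Z^{2k+1}_+,
\end{align*}
so $\nu_k$ has the core $c$ and the full integers $c-k,\dots,c-1$. Also put
$$
S_k=L(\nu_k),\qquad K(k)=K_2\otimes K_4\otimes\cdots\otimes K_{2k},\qquad
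g_k=\prod_{j=1}^k(1+t^{2j-1}).
$$
For $a\geq1$, let $\nabla_a=R\,\ind_B^{Q(2)}\u(a,-a)$. By (\ref{copies}),
$\u(a,-a)$ is a summand of $X_{(a,-a)}$. So Lemma~\ref{kos}(ii) applies to
$\nabla_a$, and in particular $\zeta_2$ acts as zero on it.

\Point{\boldmath The action of $\zeta_{2k}$}
The following lemma will be used to identify an extension class.

\begin{Lemma}\label{act}
For $1\leq k<c$, the action of $\zeta_{2k}$ on $S_k$ is non-zero.
\end{Lemma}

\begin{proof}
Write $L_a=L(a,-a)$. By Lemma~\ref{two}, $\nabla_a$ is a supermodule with socle
$L_a$. By the case $n=2$ of the Main Theorem of \cite{B1}, the quotient
$\nabla_a/L_a$ is $\approx L_{a-1}$ for $a\geq2$, and is an extension $M$ of two
trivial supermodules for $a=1$. The class of $M$ is a multiple of $\zeta_1$, so
$\mathsf H(M)$ is $A_2\oplus A_2$ or $A_2/(\zeta_1)$. Hence
$\mathsf H(M)[\zeta_2^{-1}]\neq0$. On the other hand
$\mathsf H(\nabla_a)[\zeta_2^{-1}]=0$. The long exact sequences now show that
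$\mathsf H(L_a)[\zeta_2^{-1}]\neq0$ for all $a\geq1$.

Take $a=c-1$, and let $Z=L_a\circ\cdots\circ L_a$ with $k$ factors. By (\ref{kun}),
$\zeta_{2k}$ acts on $\mathsf H(Z)=\mathsf H(L_a)^{\otimes k}$ as
$\zeta_2\otimes\cdots\otimes\zeta_2$. So it does not act nilpotently on $Z$.
Theorem~\ref{tr} and (F1) give $F_iZ=0$ for $i\neq a$. By Lemma~\ref{iso}(ii) with
$b=a$, the only composition factor of $Z$ is $L=L(c-1,\dots,c-k,k-c,\dots,1-c)$.
Therefore $\zeta_{2k}$ is non-zero on $L$. Finally, the top layer of $S_k$ shows
that $L$ is a summand of the restriction of $S_k$ to $Q(2k)$, and $\zeta_{2k}$
restricts to $\zeta_{2k}$.
\end{proof}

\Point{\boldmath The complexes $D(U_k)$}
Let $1\leq k<c$ and $F=F_{c-1}F_c$. Suppose that $\la$ has the positive core $c$
and the cap $(c-1,c+1)$. By Theorem~\ref{tr}(i),(ii) we have
$FL(\la)\approx L(\la')^{\oplus4}$, where $\la'$ has cores $c-1,c,c+1$ and
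otherwise agrees with $\la$. Moreover $[FZ:\la']=4[Z:\la]$ for $Z$ in the block of
$\la$. In the case $\la=\nu_k$ we write $\nu'$ for $\la'$. Put
$$
\alpha=(U_{k-1},1-c,c+1),\qquad\beta=(c+1,1-c,U_{k-1}).
$$
Let $R$ be a word with no entry of absolute value $c-1$, $c$ or $c+1$. In
$F_cD(U_k,R)$, only the last or the first entry of $U_k$ can be raised without
destroying alternation. After that, $F_{c-1}$ can only raise the entry $-c$ next to
it. Hence
\begin{equation}\label{cone}
FD(U_k,R)\text{ is filtered by }D(\alpha,R)^{\oplus4}\text{ and }
D(\beta,R)^{\oplus4}.
\end{equation}
We have $s(U_k)=0$ and $s(\alpha)=-s(\beta)=2k-1$. Therefore
\begin{equation}\label{sab}
s(\alpha,R)-s(U_k,R)=2k-1=s(U_k,R)-s(\beta,R),
\end{equation}
and $D(\alpha,R)\approx D(\beta,R)[1-2k]$ by Lemma~\ref{two}.

\begin{Lemma}\label{struct}
Let $0\leq k<c$, and assume that all couples of atypicality less than $2k$ are
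good. Then, up to shifts,
$$
D(U_k)\approx(S_k\otimes K(k))^{\oplus2^k},\qquad
D(\beta)\approx(L(\nu')\otimes K(k-1))^{\oplus2^k},
$$
the second statement being for $k\geq1$.
\end{Lemma}

\begin{proof}
The case $k=0$ is trivial. Let $k\geq1$, and assume the first statement for $k-1$.
Put
$$
Y=\nabla_c\circ S_{k-1},\qquad
Y'=\bigl(R\,\ind_B^{Q(2)}\u(c+1,1-c)\bigr)\circ S_{k-1}.
$$
By (\ref{copies}) and Lemma~\ref{kos}(ii), we have up to shifts that
\begin{equation}\label{YY}
D(U_k)\approx(Y\otimes K(k-1))^{\oplus2^k},\qquad
D(\beta)\approx(Y'\otimes K(k-1))^{\oplus2^k}.
\end{equation}
Apply Lemma~\ref{iso}(ii) to $D(U_k)$ with $(a,b)=(c-1,c)$, and to $D(\beta)$ with
$(a,b)=(c-2,c+1)$ and $k-1$ in place of $k$. This shows that the only composition
factor of $Y$ is $S_k$, and the only one of $Y'$ is $L(\nu')$.

The couple $(\beta,\nu')$ has atypicality $2k-2$, so it is good. Its arcs are
$k-1$ nested free caps with excesses $2k-2,\dots,4,2$. Hence
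$[D(\beta):\nu']\doteq2^kg_{k-1}$. Comparing with (\ref{YY}) and
Lemma~\ref{kos}(i) gives $[Y':\nu']\doteq1$. This proves the second statement.

Next we claim that $q:=[Y:\nu_k]$ satisfies $q\doteq1+t^{2k-1}$. By (\ref{YY}) and
(\ref{cone}) with $R$ empty, there is an integer $e$ such that
\begin{equation}\label{ineq}
t^e\,q\,g_{k-1}\leq g_{k-1}+t^{2k-1}g_{k-1}.
\end{equation}
The two terms on the right come from $\beta$ and $\alpha$ respectively. In
particular $q(1)\leq2$. If $k=1$, then $q\neq0$ by Corollary~\ref{nonzero}, and
$q(-1)=0$, so the claim holds. Now let $k\geq2$. The connecting maps in
(\ref{cone}) go from degree $i$ for $\beta$ to degree $i+1$ for $\alpha$. Since
$2k-1>1$, they cancel neither the lowest nor the highest term on the right of
(\ref{ineq}). So the lowest and highest degrees of $q$ differ by $2k-1$. Together
with $q(1)\leq2$ this proves the claim.

After a shift, the claim gives a distinguished triangle
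$$
S_k[-2k]\stackrel{\theta}{\longrightarrow}S_k\stackrel{\iota}{\longrightarrow}Y
\longrightarrow S_k[1-2k].
$$
Here $\Pi S_k\cong S_k$, as $h(\nu_k)$ is odd. By Lemma~\ref{kos}(ii), the action
of $\zeta_{2k}$ on $Y$ is induced by its action on $S_{k-1}$. That action is zero,
because $\zeta_{2k}=0$ in $A_{2k-1}$. By naturality $\iota\circ\zeta_{2k}=0$, so the
action of $\zeta_{2k}$ on $S_k$ equals $\theta\circ f$ for some endomorphism $f$ of
$S_k[-2k]$. Lemma~\ref{act} shows that $f\neq0$, so $f$ is invertible. Hence
$Y\cong S_k\otimes K_{2k}$, and the first statement follows from (\ref{YY}).
\end{proof}

\begin{Lemma}\label{hard}
Let $1\leq k<c$, and let $(\mu,\la)$ be a couple with $\mu=(U_k,R)$, where $R$ is
as above. Suppose that $C=(c-1,c+1)$ is a cap of $\la$. If all couples of smaller
atypicality are good, then so is $(\mu,\la)$.
\end{Lemma}

\begin{proof}
The atypicality of $(\mu,\la)$ is at least $2k$, so Lemma~\ref{struct} applies.
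Both $F_c$ and $F_{c-1}$ kill $D(R)$. Put $Z=L(\nu')\circ D(R)$. By (F1) and
Lemmas~\ref{struct} and \ref{kos}, we have up to shifts that
$$
FD(\mu)\approx(Z\otimes K(k))^{\oplus2^{k+2}},\qquad
D(\beta,R)\approx(Z\otimes K(k-1))^{\oplus2^k}.
$$
Hence both sides of the inequality
$$
[FD(\mu):\la']\leq4[D(\alpha,R):\la']+4[D(\beta,R):\la']
$$
from (\ref{cone}) take the same value at $t=1$, namely $2^{2k+2}$ times the value
of $[Z:\la']$. So the inequality is an equality. With $\mu'=(\beta,R)$ and
(\ref{sab}), this reads
$$
p(\mu,\la)=(v^{2k-1}+v^{1-2k})\,p(\mu',\la').
$$
The cap $C$ is free with excess $2k$, so the factor is $\Phi_C$. The other arcs
have the same factors in $(\mu',\la')$ as in $(\mu,\la)$, and $(\mu',\la')$ is
good.
\end{proof}

\section{Character formulae}\label{cf}

\Point{Proof of the Main Theorem}
We put the moves together.

\begin{Theorem}\label{good}
Every couple $(\mu,\la)$ is good.
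\end{Theorem}

\begin{proof}
We use induction on the atypicality $d$. The operations in Lemmas~\ref{hop} and
\ref{core} change neither $d$ nor whether the couple is good.

{\em Case one: $d=0$.} We may assume that $\mu=\la$. Reversing $\la$ by means of
Lemma~\ref{two} shifts $D(\la)$ up by $\binom n2$ degrees, and there is no
cohomology above degree $\binom n2$ by (I2). So $D(\la)$ is concentrated in degree
$0$. Since $L(\la)$ occurs once in $H^0(G/B,\la)$ and $s(\la)=-\binom n2$, we get
$p(\la,\la)=1$. There are no arcs, so $\Phi(\la,\la)=1$ too.

{\em Case two: $d>0$ and $\la$ has no caps.} Let $(0,b)$ be the first ray, so that
$1,\dots,b-1$ are cores. Move all their pairs to $0$. Then interchange $b$ with
each of them in turn, so that the ray becomes $(0,1)$. Apply Lemma~\ref{short}.

{\em Case three: $\la$ has a cap.} We first make room on the left. Use
Lemma~\ref{core}(iii) to add a simple core far to the right. Suppose that $j+1$ is
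a simple core, with $j\geq1$. If $j$ is not a core, interchange the two. If $j$ is
a core, move all its pairs to $j+1$. In both cases $j$ is now a simple core.
Continuing down to $j=1$, we have translated the original configuration one step
to the right, apart from the signs of the cores, and placed a simple core at $1$.
Doing this $d$ times, we may assume that $1,\dots,d$ are cores.

Now choose a cap $(a,b)$ with nothing but cores between its ends. If one of its
ends is full, move all pairs from these cores to that end. The cores are then
simple, so they can be moved out of the cap past its left end, and
Lemma~\ref{short} applies. The same works if the cores carry no pairs at all.

Otherwise both ends are empty and the cores carry $k\geq1$ pairs in total. Move
these pairs to $c=b-1$, and move the other cores out of the cap. By
Lemma~\ref{core}(i) we may assume that the core $c$ is positive. Since
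$k\leq d<c$, Lemma~\ref{hard} applies.
\end{proof}

It remains to return from $X_\mu$ to $\u(\mu)$. Let $\mu\in\Z^n$ and $P$ be as in
the Main Theorem. Let $Z_P$ be the $\circ$-product with one factor for each block
of $P$, namely $X_{\mu_r}$ for a non-zero entry $\mu_r$ and $\C_{n_j}$ for a block
of $n_j$ zeros. By (\ref{copies}),
$$
Z_P\approx\bigl(R\,\ind_P^G\u(\mu)\bigr)^{\oplus2^{\lfloor h(\mu)/2\rfloor}}.
$$
By Lemma~\ref{zero}(i), $[Z_B:\la]=[n_1]^!\cdots[n_l]^!\,[Z_P:\la]$. By
Lemma~\ref{two}(ii), moving the zeros of $\mu$ to the front multiplies
$[Z_B:\la]$ and $[D(\mu):\la]$ by the same power of $t$. When $\mu=(0^z,R)$,
Lemmas~\ref{zero} and \ref{kos} show that these two polynomials are obtained from
$[\C_z\circ D(R):\la]$ by multiplying by $[z]^!$ and by $\prod_{j=0}^{z-1}(1+t^j)$
respectively. So for every $\mu$,
$$
[Z_P:\la]=\frac{[z]^!}{[n_1]^!\cdots[n_l]^!}\cdot
\frac{[D(\mu):\la]}{\prod_{j=0}^{z-1}(1+t^j)}.
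$$
Part (1) of the Main Theorem now follows from Lemma~\ref{two} and
Corollary~\ref{nonzero}. Part (2) follows from (I1) and Theorem~\ref{good}.

\Point{Dominant weights}
Let $\mu\in\Z^n_+$, take $P$ as large as possible, and write
$H^i(\mu)=H^i(G/P,\mu)$. These are the supermodules whose alternating sum is the
Euler characteristic $E(\mu)$ of \cite[\S4-b]{B1}. Given a couple $(\mu,\la)$, put
$\ell_0=z(\mu)$. For $j=1,\dots,z(\la)$, put $\ell_j=\ell_{j-1}+1$ if $f_j$ is full
for $\mu$, and $\ell_j=\ell_{j-1}-1$ if it is empty.

\begin{Corollary}\label{dom}
Suppose that every cap of $\la$ has exactly one end which is full for $\mu$, and
that all $\ell_j\geq0$. Then
$$
\sum_{i\geq0}[H^i(\mu):L(\la)]\,t^i=
\prod_{\substack{1\leq j\leq z(\la)\\f_j\text{ full for }\mu}}(1+t^{\ell_{j-1}}).
$$
Otherwise $L(\la)$ occurs in no $H^i(\mu)$.
\end{Corollary}

\begin{proof}
Every full integer has $m_a=\sigma_a=1$, and every core is simple. Suppose that
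some cap does not have exactly one full end, and choose an innermost such cap. It
has either excess $0$ or $\sigma_a=\sigma_b=1$, so its factor is zero. If there is
no such cap, then all caps have excess $1$ and factor $1$, and the $j$th ray has
excess $\max(\ell_{j-1},\ell_j)$. These excesses are all positive if and only if
all $\ell_j\geq0$. In that case every full integer is an end of an arc by
Lemma~\ref{pos}, and counting entries gives $\ell_{z(\la)}=0$.

A step from $\ell-1$ up to $\ell$ contributes $v^{\ell-1}$, and a step from $\ell$
down to $\ell-1$ contributes $v^{1-\ell}(1+t^{\ell-1})$. Let $z=z(\mu)$. Between
the levels $\ell-1$ and $\ell$, there is one more down step than up step if
$\ell\leq z$, and there are equally many otherwise. So $\Phi(\mu,\la)$ is the
asserted product multiplied by $v^{-\binom z2}\prod_{j=0}^{z-1}(1+t^j)$. Since
$\binom n2+s(\mu)=\binom z2$, this multiplier cancels in the Main Theorem.
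\end{proof}

\begin{Remark}\rm
Put $t=-1$. As $\ell_j\equiv z(\la)-j$ modulo $2$, the product is non-zero exactly
when $z(\la)-j$ is odd for each full $f_j$. It then equals
$2^{(z(\la)-z(\mu))/2}$. Any set of such $f_j$ can be the set of full ones, and
either end of each cap can be the full one. These are the choices allowed by rules
(2) and (1), respectively, in the Main Theorem of \cite{B1}. So we recover that
theorem.
\end{Remark}

\begin{Corollary}\label{kempf}
Let $\mu\in\Z^n_+$. Then $H^i(\mu)=0$ for all $i>0$ if and only if
$\#\{r:|\mu_r|<b\}<b$ for every full integer $b$ of $\mu$.
\end{Corollary}

\begin{proof}
For $a\geq0$, put $y(a)=\#\{r:|\mu_r|\leq a\}-a$. This walk starts at $z(\mu)$. It
rises by one at each full integer, falls by one at each empty integer, and is level
at the cores. In the non-zero case of Corollary~\ref{dom}, we have
$\ell_{j-1}=y(f_j-1)$. So higher cohomology can only occur if some full $b$ has
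$y(b-1)\geq1$, that is, $\#\{r:|\mu_r|<b\}\geq b$.

Conversely, suppose that there is such a $b$. Call a non-core $a$ {\em high} if
$y(a-1)\geq0$ and $y(a)\geq0$. Match each full integer that is not high with the
last preceding empty integer at which the walk steps between the same two levels.
Let $\la$ be the dominant weight with the same signed cores as $\mu$, whose full
integers are the matched empty integers of $\mu$, and for which $z(\la)$ is the
number of high integers. The high steps form a path from $z(\mu)$ to $0$, so $\la$
has length $n$. Its caps are the matched pairs, and its rays end at the high
integers. By Corollary~\ref{dom}, its polynomial is non-zero and has the factor
$1+t^{y(b-1)}$.
\end{proof}

\Point{Examples and remarks}
We end with three computations.

\begin{Example}\rm
Let $\mu=(2,1,-1,-2)$, a regular dominant weight. The non-zero polynomials in
Corollary~\ref{dom} are $1$ for $\la=\mu$, $2$ for $\la=(2,0,0,-2)$, and $2(1+t)$
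for $\la=0$. So $H^0(\mu)$ and $H^1(\mu)$ each have two trivial composition
factors, although $d_{\mu,0}=0$ in the notation of \cite{B1}.
\end{Example}

\begin{Example}\rm
Let $\mu=(1,-1,1,-1)$ and $P=B$. The Euler characteristic is zero, but $\mu$ is
alternating, with $s(\mu)=-2$. The non-zero polynomials are $2t(1+t)$ for
$\la=(1,0,0,-1)$ and $2t(1+t)(1+t^2)$ for $\la=0$.
\end{Example}

\begin{Example}\rm
For $\mu=\la=0$, the rays have excesses $n,n-1,\dots,1$. The formula reduces to
$[n]^!/[n_1]^!\cdots[n_l]^!$. For $P=B$ this agrees with \cite{GGNW}.
\end{Example}

The Main Theorem determines the composition factors of the cohomology groups, and
hence their characters, but not their submodule lattices. We have not considered
non-integral weights. Nor does the argument address the conjecture on category
$\mathcal O$ in \cite[\S4-h]{B1}, which is known to need modification
\cite[Remark 5.11]{CKW}.

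\end{document}
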